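\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Operator norms and spectral gap in sparse random Cayley graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sum of $r$ independent uniform elements of a finite group in a
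nontrivial irreducible representation of dimension at most $D$. For all $r$ and
$D$, we determine its largest possible expected norm up to a universal constant.
In particular, $O(\log\log D)$ elements suffice for the average to have small
norm. This matches a lower bound of Lovett, Moore and Russell, and settles the
quantitative form of a question of Wigderson. We deduce that $O(\log n)$ random
permutations define an expanding Cayley graph of $\mathfrak S_n$, and that
$O(\log\log|\Gamma|)$ random elements do so in every nonabelian finite simple
group $\Gamma$. Both bounds are exponentially smaller than those of the
Alon--Roichman theorem. The proof compares Schatten norms with those of a dense
model, in the spirit of \cite{LR22}, and then shows that a Schatten norm of order
$\log r$ already controls the operator norm.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite group and let $g_1,\ldots,g_r$ be independent uniform
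elements of $\Gamma$. The random Cayley graph joins each $x\in\Gamma$ to
$g_i^{\pm1}x$ for $1\le i\le r$. Denote by $\lambda(\Gamma,r)$ the norm of its
normalized adjacency operator on the functions of mean zero. The theorem of Alon
and Roichman \cite{AR94}, in the form obtained in \cite{LaR04,LoS04}, states that
\begin{equation}\label{eq:AR}
\E[\lambda(\Gamma,r)]\le C\sqrt{\frac{\log|\Gamma|}{r}} .
\end{equation}
Thus $O(\log|\Gamma|)$ random elements give an expander, and abelian groups
require that many.

For nonabelian simple groups, a bounded number of random elements is expected to
be enough. This is known for groups of Lie type of bounded rank
\cite{BG08,BGGT15}. The symmetric group $\mathfrak S_n$ has expanding generating
sets of bounded size \cite{Kas07}, but the behavior of random ones is a well-known
open problem, see \cite{Mag25}. Progress has been made in small representations:
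on $k$-tuples for fixed $k$ \cite{FJRST98}, on $k$-tuples for $k$ up to a small
power of $n$ \cite{Cas24}, and on the natural module of a classical group
\cite{EJ22}. For the Cayley graph of $\mathfrak S_n$ itself, the best bound we
know of on the number of random generators needed for expansion is the
$O(n\log n)$ given by \eqref{eq:AR}.

The difficulty is already present in a single nontrivial irreducible
representation $\pi$ of dimension $D$. Wigderson conjectured that
$\|r^{-1}\sum_i\pi(g_i)\|$ is small once $r$ exceeds an absolute constant. Lovett,
Moore and Russell \cite{LMR15} refuted this with examples in which $r$ must be at
least of order $\log\log D$. In the other direction, the matrix Chernoff bound
\cite{AW02} shows that $r=O(\log D)$ suffices, and \cite{BH24} identifies the norm
asymptotically when $r\gg\log^4D$. To our knowledge, the exponential gap between
$\log\log D$ and $\log D$ has remained open.

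Our main result closes this gap. We prove that
\begin{equation}\label{eq:intro}
\E\Big\|\frac1r\sum_{i=1}^r\pi(g_i)\Big\|\le C\sqrt{\frac{\log\log(16D)}{r}},
\end{equation}
and we find the exact order of the worst case for every $r$ and $D$
(Theorem \ref{thm:main}). It follows that $|\Gamma|$ may be replaced in
\eqref{eq:AR} by the number of conjugacy classes. Combining the method with known
character bounds, we obtain expansion with $O(\log n)$ random generators in
$\mathfrak S_n$, and with $O(\log\log|\Gamma|)$ random generators in every
nonabelian finite simple group. We do not reach a bounded number of generators.

We end this section by describing the proof. Leibzirer and Rosenthal \cite{LR22},
extending \cite{BH16,LHY18}, bound the norm of a sparse random matrix with
dependent entries as follows. They expand a Schatten norm as a sum over words,
group the words into equivalence classes, and compare the sum with the one for a
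dense model whose norm is known. The dense model is much smaller than the original
one, so that the ambient dimension almost disappears from the bound.

Our proof has two steps. In the first, a similar
comparison of words (Section \ref{sec:dense}) bounds the Schatten norms of low
order. It cannot reach the order $\log D$, since such high moments may be dominated
by rare events, for instance that all the $g_i$ lie in a proper subgroup. The new
ingredient (Theorem \ref{thm:compression}) is that the order $\log r$ is enough, as
if the dimension were polynomial in $r$. The reason is Schur's lemma. If the large
eigenvalues of a partial sum occupy a fraction $e^{-f}$ of the space, then the next
summand has variance $e^{-f}$ on their span. This allows us to use exponential
moments of order $f/2$, and these show that a slightly higher threshold is exceeded
on a fraction of at most $e^{-2f}$. After $O(\log\log D)$ rounds no eigenvalue is
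left. The exponential moment is that of Ahlswede and Winter \cite{AW02}, and moving
thresholds are familiar from \cite{BSS12,SV13}.

\section{Preliminaries and results}\label{sec:results}

For a $D\times D$ matrix $M$, let $\|M\|$ be its operator norm, $\tr M$ its
\emph{normalized} trace, and $\|M\|_{\ell}=(\tr|M|^\ell)^{1/\ell}$ its normalized
Schatten norm. For Hermitian $M$, let $\one(M>a)$ be the spectral projection
associated with $(a,\infty)$. Thus $\tr\one(M>a)$ is the fraction of the
eigenvalues that exceed $a$. All representations are unitary.

\begin{defn}
A random Hermitian $D\times D$ matrix $Y$ is \emph{isotropic} if $\|Y\|\le1$,
$\E Y=0$, and
\begin{equation}\label{eq:iso}
\E[YZY]\le(\tr Z)\,I\qquad\text{for every deterministic }Z\ge0 .
\end{equation}
Given i.i.d.\ copies $Y_1,\ldots,Y_r$ of $Y$, we write $S_j=Y_1+\cdots+Y_j$ and
$S_0=0$.
\end{defn}

\begin{rem*}
Let $\pi$ be a nontrivial irreducible representation of a compact group, let $g$ be
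Haar distributed, and let $|z|=1$. Then $Y=\frac12(z\pi(g)+\bar z\pi(g)^*)$ is
isotropic. Indeed $\E\pi(g)=0$, and for every vector $v$
\[
\|Z^{1/2}Yv\|^2\le\tfrac12\|Z^{1/2}\pi(g)v\|^2+\tfrac12\|Z^{1/2}\pi(g)^*v\|^2 .
\]
By Schur's lemma, the right hand side has mean $(\tr Z)\|v\|^2$.
\end{rem*}

Define
\[
m=m(D):=\log\log(16D),\qquad
\kappa=\kappa(r,D):=1+\frac{m}{\log(2+r/m)},\qquad
\Phi(r,D):=\sqrt{r\kappa}.
\]
Note that $m\ge1$, that $\Phi$ is increasing in $D$, and that
$\sqrt r\le\Phi\le\sqrt{3rm}$. Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $C,c>0$ such that the following holds for all
$r,D\ge1$.
\begin{enumerate}
\item Let $\pi$ be a nontrivial irreducible representation of dimension at most $D$
of a compact group, and let $g_1,\ldots,g_r$ be independent and Haar distributed.
For every $t\ge1$, with probability at least $1-e^{-t}$,
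\[
\Big\|\sum_{i=1}^r\pi(g_i)\Big\|\le
C\Big(\Phi(r,D)+\sqrt{\frac{rt}{\dim\pi}}+r^{1/3}t^{2/3}\Big).
\]
Consequently $\E\|\sum_i\pi(g_i)\|\le C\min\{r,\Phi(r,D)\}$.
\item There is a finite group with a nontrivial irreducible representation $\pi$ of
dimension at most $D$ such that $\E\|\sum_i\pi(g_i)\|\ge c\min\{r,\Phi(r,D)\}$.
\end{enumerate}
\end{thm}

The upper bound rests on the next theorem. Its small failure probability is what
allows us to treat many representations at once.

\begin{thm}[From Schatten norms to the operator norm]\label{thm:compression}
Let $Y$ be an isotropic $D\times D$ matrix. For all $\ell\ge2\log(r+1)$, $B>0$ and
$u\ge0$,
\[
\P\Big(\max_{j\le r}\|S_j\|_\ell\le B\ \text{ and }\
\|S_r\|>eB+60\,\Phi(r,D)+2u\Big)\le e^{-u\ell/2}.
\]
\end{thm}

We turn to Cayley graphs. Let $\cl(\Gamma)$ be the number of conjugacy classes of
$\Gamma$.

\begin{cor}\label{cor:classes}
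If $\mathcal F$ is a finite family of nontrivial irreducible representations of
dimension at most $D$, then
\[
\E\max_{\pi\in\mathcal F}\Big\|\frac1r\sum_{i=1}^r\pi(g_i)\Big\|
\le C\sqrt{\frac{m(D)+\log|\mathcal F|}{r}} .
\]
Moreover, $\E[\lambda(\Gamma,r)]\le C\sqrt{r^{-1}\log\cl(\Gamma)}$ for every
nontrivial finite group $\Gamma$.
\end{cor}

For example, $O(\log\log N)$ random elements of any $2$-transitive group on $N$
points define an expanding Schreier graph. For $\mathfrak S_n$, the corollary gives
expansion with $O(\sqrt n)$ generators. This can be improved considerably.

\begin{thm}[Symmetric and alternating groups]\label{thm:sym}
Let $\Gamma$ be $\mathfrak S_n$ or $\mathfrak A_n$, with $n\ge3$. For all
$1\le r\le n^2$,
\[
\E[\lambda(\Gamma,r)]\le\frac{C}{\sqrt r}
\Big(1+\frac{\log n}{\log(2+r/\log n)}\Big)^{1/2}.
\]
\end{thm}

When $r\ge n^\delta$ for a fixed $\delta>0$, this is $O(r^{-1/2})$, which is the
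order of the Ramanujan bound.

\begin{thm}[Simple groups]\label{thm:simple}
There are absolute constants $C,c>0$ such that for every nonabelian finite simple
group $\Gamma$ and all $1\le r\le\log|\Gamma|$,
\[
\E[\lambda(\Gamma,r)]\le C\Big(\frac{\log\log|\Gamma|}{r}\Big)^{c}.
\]
\end{thm}

\begin{cor}[Spectral gap]\label{cor:gap}
For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If
$\Gamma$ is a nonabelian finite simple group, or $\mathfrak S_n$ with $n\ge3$, and
if $r\ge C_\varepsilon\log\log|\Gamma|$, then
\[
\P(\lambda(\Gamma,r)>\varepsilon)\le e^{-\varepsilon^2r/8}.
\]
\end{cor}

\paragraph{Conventions.} The letters $C,c$ stand for positive absolute constants,
which need not be the same at each occurrence. Constants with a subscript are fixed
once chosen. For a finite group we put
\[
s_j:=\frac12\sum_{i=1}^j(g_i+g_i^{-1})\in\mathbb C[\Gamma],
\]
so that $r\lambda(\Gamma,r)$ is the maximum of $\|\pi(s_r)\|$ over the nontrivial
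irreducible $\pi$. We regard $s_j^\ell$ as a nonnegative measure on $\Gamma$ of
total mass $j^\ell$. Note that $s_j^\ell\le s_r^\ell$ pointwise for $j\le r$.

\section{Comparison with a dense model}\label{sec:dense}

In this section $Y$ is isotropic, and $W$ is the centered Gaussian Hermitian matrix
whose entries have the same covariance as those of $Y$.

\subsection{Bounding the moments of the norm of $W$}

\begin{lem}\label{lem:gauss}
For every $\ell\ge1$ we have $(\E\|W\|^\ell)^{1/\ell}\le C(1+\sqrt{\ell/D})$.
\end{lem}

\begin{proof}
For a unit vector $x$, applying \eqref{eq:iso} to $Z=xx^*$ gives
$\E\langle x,Wx\rangle^2=\E\langle x,Yx\rangle^2\le1/D$. The unit sphere of
$\mathbb C^D$ has a $\frac14$-net $\mathcal N$ with $|\mathcal N|\le9^{2D}$, and
$\|W\|\le2\max_{x\in\mathcal N}|\langle x,Wx\rangle|$. Hence
$\P(\|W\|>2t)\le2\cdot9^{2D}e^{-Dt^2/2}$, and the lemma follows by integration.
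\end{proof}

\subsection{Bounding the Schatten norms of $S_r$}

The next estimate is a crude form of the universality principle of \cite{BH24}. We
prove it directly, using equivalence classes of words as in
\cite[Section 4]{LR22}.

\begin{prop}\label{prop:words}
For every even $\ell\ge2$,
\[
\big(\E\|S_r\|_\ell^\ell\big)^{1/\ell}\le
C\Big(\sqrt r+\sqrt{\frac{r\ell}{D}}+r^{1/3}\ell^{2/3}\Big).
\]
\end{prop}

\begin{proof}
Since $\|S_r\|\le r$, we may assume that $\ell\le r$. We have
\[
\E\|S_r\|_\ell^\ell=\sum_{w\in[r]^\ell}\E\tr(Y_{w_1}\cdots Y_{w_\ell}).
\]
Call two words equivalent if they differ by a permutation of $[r]$. Equivalent
words contribute equally. The classes correspond to partitions of $[\ell]$, and a
partition with $b$ blocks accounts for $r(r-1)\cdots(r-b+1)\le r^b$ words.
Partitions with a singleton contribute zero, because $\E Y=0$.

Fix the union $J\subseteq[\ell]$ of the blocks of size at least $3$, and fix the
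partition $\sigma$ of $J$ into these blocks. Put $j=|J|$. It remains to choose a
pairing of $[\ell]\setminus J$. All such pairings account for the same number of
words, which is at most $r^{|\sigma|+(\ell-j)/2}$. Condition on the matrices in the
positions of $J$. By Wick's formula, the sum of the expected traces over all
pairings equals the expected trace of the product in which the same matrix $W$
occupies every position outside $J$. The matrices in $J$ are contractions. By
H\"older's inequality, this sum is therefore at most $\gamma^{\ell-j}$ in absolute
value, where $\gamma=(\E\|W\|^\ell)^{1/\ell}$. Thus
\[
\E\|S_r\|_\ell^\ell\le\sum_{j=0}^{\ell}\binom{\ell}{j}(\gamma\sqrt r)^{\ell-j}N_j,
\qquad N_j:=\sum_\sigma r^{|\sigma|},
\]
where $\sigma$ runs over the partitions of $[j]$ into blocks of size at least $3$.

For $0<x\le1$ we have
$\sum_jN_jx^j/j!=\exp(r\sum_{i\ge3}x^i/i!)\le e^{rx^3}$. Taking
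$x=(\ell/r)^{1/3}$ and using $j!\le\ell^j$ gives
$N_j\le e^\ell(r^{1/3}\ell^{2/3})^j$. Hence
\[
\E\|S_r\|_\ell^\ell\le e^\ell\big(\gamma\sqrt r+r^{1/3}\ell^{2/3}\big)^\ell,
\]
and Lemma \ref{lem:gauss} completes the proof.
\end{proof}

\section{Bounding the operator norm of $S_r$}

\subsection{Proof of Theorem \ref{thm:compression}}

\subsubsection{Adding one summand}

\begin{lem}\label{lem:step}
Let $Y$ be isotropic, and let $H$ be a deterministic Hermitian matrix with
$\tr\one(H>a)\le\delta$. For all $\beta,\Delta>0$,
\[
\E\tr e^{\beta(H+Y)}\le
e^{\beta/\Delta}\big(1+\delta\beta e^\beta\big)\tr e^{\beta H}
+e^{\beta(a+1+\Delta)} .
\]
\end{lem}

\begin{proof}
Let $P=\one(H>a)$, $Q=I-P$ and $X=PYP$. Since $\|Y\|\le1$, every vector $v$
satisfies
\[
\langle v,(Y-X)v\rangle\le2\|Pv\|\|Qv\|+\|Qv\|^2
\le\Delta^{-1}\|Pv\|^2+(1+\Delta)\|Qv\|^2 .
\]
Therefore
\[
H+Y\le\big(PH+X+\Delta^{-1}P\big)+(a+1+\Delta)Q .
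\]
The right hand side is block diagonal with respect to $P$ and $Q$. The map
$M\mapsto\tr e^M$ is monotone, so the Golden--Thompson inequality on the range of
$P$ gives
\begin{equation}\label{eq:GT}
\tr e^{\beta(H+Y)}\le e^{\beta/\Delta}\tr\big(Pe^{\beta H}e^{\beta X}\big)
+e^{\beta(a+1+\Delta)} .
\end{equation}
Now $\|X\|\le1$ and $\E X=0$, while \eqref{eq:iso} yields
\[
\E X^2=P\,\E[YPY]\,P\le\delta I .
\]
Since $e^{\beta x}\le1+\beta x+\beta e^\beta x^2$ for $|x|\le1$, we obtain
$\E e^{\beta X}\le(1+\delta\beta e^\beta)I$. As $0\le Pe^{\beta H}\le e^{\beta H}$,
the lemma follows by taking expectations in \eqref{eq:GT}.
\end{proof}

\subsubsection{Reducing the number of large eigenvalues}

Fix $\Delta\in[2,r+1]$ and put $H_j:=S_j-(2j/\Delta)I$. For $a,f\ge0$ define the
event
\[
\mathcal E(a,f):=\big\{\tr\one(H_j>a)\le e^{-f}\ \text{ for all }0\le j\le r\big\}.
\]

\begin{lem}\label{lem:round}
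If $f\ge2\log(r+1)$ and $a,v\ge0$, then
\[
\P\big(\mathcal E(a,f)\setminus\mathcal E(a+3\Delta+2+v,\ \Delta f)\big)
\le e^{-vf/2}.
\]
\end{lem}

\begin{proof}
Let $\beta=f/2$ and $M_j=\tr e^{\beta H_j}$. Note that
$e^\beta\ge r+1\ge\Delta$, and hence
\[
1+e^{-f}\beta e^\beta=1+\beta e^{-\beta}\le e^{\beta/\Delta}.
\]
Apply Lemma \ref{lem:step} conditionally on $Y_1,\ldots,Y_j$, and recall that
$H_{j+1}=H_j+Y_{j+1}-(2/\Delta)I$. We get
\begin{equation}\label{eq:drift}
\E[M_{j+1}\mid Y_1,\ldots,Y_j]\le M_j+e^{\beta(a+1+\Delta)}
\qquad\text{on }\{\tr\one(H_j>a)\le e^{-f}\}.
\end{equation}
Put $x=e^{\beta(a+\Delta+2+v)}$. Let $T$ be the first $j\le r$ for which
$\tr\one(H_j>a)>e^{-f}$ or $M_j>x$, and let $T=r$ if there is no such $j$. Then $T$
is a stopping time, and \eqref{eq:drift} applies on $\{T>j\}$. Since $M_0=1$,
\[
\E M_T\le(r+1)e^{\beta(a+1+\Delta)}\le e^{\beta(a+\Delta+2)} .
\]
On the event in the statement, the first reason for stopping never occurs.
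Moreover, for some $j$ more than a fraction $e^{-\Delta f}$ of the eigenvalues of
$H_j$ exceed $a+3\Delta+2+v$, and for this $j$
\[
M_j>e^{-\Delta f}e^{\beta(a+3\Delta+2+v)}=x .
\]
Hence $M_T>x$ on this event. By Markov's inequality its probability is at most
$e^{-\beta v}$.
\end{proof}

\subsubsection{Completing the proof}

If $r<m$, then $\kappa\ge r/\log3$, so $\|S_r\|\le r\le2\Phi$ and there is nothing
to prove. Assume that $r\ge m$. Then $\kappa\le2m\le2r$. Choose
\[
\Delta:=\max\big\{2,\sqrt{r/\kappa}\big\},\qquad
K:=\Big\lceil\frac{m}{\log\Delta}\Big\rceil .
\]
We have $\Delta\le r+1$ and $\sqrt{r/\kappa}\le\Delta\le\sqrt{8r/\kappa}$. Also
$\Delta^4\ge\max\{16,2r/m\}\ge2+r/m$, which gives $K\le4\kappa$.

For $k\ge0$ define
\[
f_k=\Delta^k\ell,\qquad v_k=2+2^{-k}u,\qquad a_0=eB,\qquad
a_{k+1}=a_k+3\Delta+2+v_k .
\]
If $\max_j\|S_j\|_\ell\le B$, then $\mathcal E(a_0,f_0)$ holds, by Markov's
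inequality for the eigenvalues of $S_j$. By Lemma \ref{lem:round}, and since
$f_k\ge2^k\ell$ and $\ell\ge\log4$,
\[
\P\big(\mathcal E(a_0,f_0)\setminus\mathcal E(a_K,f_K)\big)
\le\sum_{k=0}^{K-1}e^{-v_kf_k/2}
\le e^{-u\ell/2}\sum_{k\ge0}4^{-2^k}\le\tfrac12e^{-u\ell/2}.
\]
Finally $f_K\ge e^m>\log D$. So on $\mathcal E(a_K,f_K)$, the fraction of
eigenvalues of $H_r$ above $a_K$ is smaller than $1/D$, and is therefore zero. The
largest eigenvalue of $S_r$ is then at most
\[
a_K+\frac{2r}{\Delta}\le eB+2u+5K\Delta+\frac{2r}{\Delta}
\le eB+2u+(20\sqrt8+2)\Phi\le eB+2u+60\Phi .
\]
The same argument applies to $-Y$, which is also isotropic. This proves
Theorem \ref{thm:compression}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{The upper bound}

Since $\Phi$ is increasing in $D$, we may assume that $D=\dim\pi$. Let $Y$ be the
real or the imaginary part of $\pi(g)$, and let $\ell$ be the least even integer
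with
\[
\ell\ge t+2+\min\{2\log(r+1),\log D\}.
\]
We have $\log D\le D$ and $r^{1/3}\log^{2/3}(r+1)\le C\sqrt r$. Hence
Proposition \ref{prop:words} gives
\[
\E\|S_r\|_\ell^\ell\le M^\ell,\qquad
M:=C\big(\sqrt r+\sqrt{rt/D}+r^{1/3}t^{2/3}\big).
\]
If $\log D\le2\log(r+1)$, we use $\|S_r\|^\ell\le D\|S_r\|_\ell^\ell$ and obtain
$\P(\|S_r\|>eM)\le De^{-\ell}\le e^{-t-2}$.

Otherwise $\ell\ge2\log(r+1)$. The sequence $\|S_j\|_\ell^\ell$ is a submartingale,
so Doob's inequality gives $\P(\max_j\|S_j\|_\ell>eM)\le e^{-\ell}$.
Theorem \ref{thm:compression} with $B=eM$ and $u=2$ now yields
\[
\P\big(\|S_r\|>e^2M+60\Phi+4\big)\le2e^{-\ell}\le2e^{-t-2}.
\]
Adding the real and imaginary parts proves the tail bound. The bound on the
expectation follows by integration and from $\|\sum_i\pi(g_i)\|\le r$.

\subsubsection{The lower bound}

We look for a small region on which a random signing is constant, as is done for
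Rademacher matrices in \cite{Seg00,Lat24}. Let $y=\min\{r,\kappa-1\}$, so that
$\min\{r,\Phi\}\le\sqrt{r(1+y)}$. The nontrivial character of
$\mathbb Z/2\mathbb Z$ gives the lower bound $c\sqrt r$. We may therefore assume
that $y$, and hence also $m$, exceeds a large absolute constant.

We have $y\le2m$ and $y\log(r/y)\le2m$. The second bound is trivial if $y=r$, and
otherwise it follows from $r/y=x\log(2+x)\le(2+x)^2$, where $x=r/m$. Let
$h=\lfloor\theta y\rfloor\ge1$, where $\theta\le\frac12$ is a small absolute
constant. Since $h\mapsto h\log(er/h)$ is increasing on $(0,r]$,
\[
h\log(er/h)\le2\theta m\big(1+\log(e/\theta)\big)\le m/3 .
\]
Put $N=(er/h)^h$ and $n=\lfloor\log_2D\rfloor$. For large $D$ we have $e^m\le n$.
Therefore $r\le N\le n^{1/3}$ and $2^n\ge N^22^{rN}$.

Let $\Gamma$ be the group of the operators on $\ell^2(\mathbb F_2^n)$ of the form
\[
F\mapsto\eta(\cdot)F(\cdot+a),\qquad
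\eta:\mathbb F_2^n\to\{\pm1\},\quad a\in\mathbb F_2^n ,
\]
and let $\pi$ be its defining representation. An operator that commutes with
$\Gamma$ is diagonal and translation invariant, so $\pi$ is irreducible. Write
$g_i=(\eta_i,a_i)$ and condition on the $a_i$. Let $U$ be the set of sums of at
most $h$ of the $a_i$. Then $|U|\le N$, so $U$ has at least $2^n/N^2\ge2^{rN}$
disjoint translates. On each of them, independently, all the $\eta_i$ are
identically $1$ with probability at least $2^{-rN}$. Hence, with probability at
least $1-1/e$, this happens on some translate $z+U$.

Let $\phi\ge0$ be the unit vector in $\ell^2(\mathbb F_2^r)$ that is supported on
the Hamming layers $h-1$ and $h$, and is constant with squared norm $\frac12$ on
each of them. Then
$\sum_i\langle\phi,\phi(\cdot+e_i)\rangle=\sqrt{h(r-h+1)}$. Define $F\ge0$ by
\[
F(x)^2=\sum_{v\in\mathbb F_2^r:\ z+\sum_iv_ia_i=x}\phi(v)^2 .
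\]
This is a unit vector supported on $z+U$. By the Cauchy--Schwarz inequality on each
fiber,
\[
\sum_i\langle F,\pi(g_i)F\rangle=\sum_i\langle F,F(\cdot+a_i)\rangle
\ge\sum_i\langle\phi,\phi(\cdot+e_i)\rangle\ge\sqrt{hr/2}\ge c\sqrt{r(1+y)} .
\]
This proves Theorem \ref{thm:main}.\qed

\section{The spectral gap of random Cayley graphs}

\subsection{Proof of Corollary \ref{cor:classes}}

By Theorem \ref{thm:main}, each $\pi\in\mathcal F$ satisfies
$\|\sum_i\pi(g_i)\|\le C\sqrt{r(m+t)}$ with probability at least $1-e^{-t}$. Here
we use $r^{1/3}t^{2/3}\le\sqrt{rt}$ when $t\le r$, and the trivial bound $r$ when
$t>r$. A union bound and integration over $t$ prove the first claim.

For the second, let $\mathcal F$ consist of all the $\cl(\Gamma)-1$ nontrivial
irreducible representations. Pyber \cite{Pyb92} proved that
$\cl(\Gamma)\ge c\log|\Gamma|/(\log\log|\Gamma|)^8$ for $|\Gamma|\ge4$. Hence
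$m(|\Gamma|)\le C\log\cl(\Gamma)$.\qed

\subsection{Proof of Theorem \ref{thm:sym}}

Write $\Phi=\Phi(r,|\Gamma|)$ and $m=m(|\Gamma|)$. Since $m$ is of order $\log n$,
we need to show that $\E[r\lambda(\Gamma,r)]\le C\Phi$. We may assume that $n$ is
large and that $m\le r\le n^2$.

The \emph{level} of a partition $\nu$ of $n$ is $n-\max\{\nu_1,\nu_1'\}$. Every
irreducible representation $\pi$ of $\Gamma$ is a constituent of a Specht module
$V_\nu$ with $\dim\pi\ge\frac12\dim V_\nu$, and we assign to $\pi$ the level of
$\nu$. The number of partitions of $k$ is at most $e^{3\sqrt k}$. So for large $k$,
the number of irreducible representations of level at most $k$ is at most
\begin{equation}\label{eq:count}
4(k+1)e^{3\sqrt k}\le e^{5\sqrt k}.
\end{equation}

Let $\fix(g)$ be the number of fixed points of $g$, and put
$A:=\{g\in\Gamma:\fix(g)\ge n/2\}$. Roichman's theorem \cite{Roi96} provides
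absolute constants $b>0$ and $q\in(0,1)$ such that
\[
\frac{|\chi_\nu(g)|}{\chi_\nu(1)}\le
\max\Big\{\frac{\nu_1}{n},\frac{\nu_1'}{n},q\Big\}^{b(n-\fix(g))}.
\]
In particular, there is $c_1>0$ such that this ratio is at most $e^{-c_1k}$ whenever
$\nu$ has level $k$ and $g\notin A$. Set
\[
k_0:=\big\lceil\max\{6,8/c_1\}\log n\big\rceil^2,\qquad
\ell_k:=2\lceil\sqrt k\rceil .
\]

\begin{lem}\label{lem:criterion}
Fix $B\ge1$. With probability at least $1-n^{-5}$, the following holds for all
$k>k_0$. If $s_r^{\ell_k}(A)\le B^{\ell_k}$, then $\|\pi(s_r)\|\le C(B+\Phi)$ for
every $\pi$ of level $k$.
\end{lem}

\begin{proof}
Write $\ell=\ell_k$. By the choice of $k_0$ we have $\ell\ge2\log(r+1)$ and
$\ell\log r\le8\sqrt k\log n\le c_1k$. Suppose that $s_r^\ell(A)\le B^\ell$. Since
$\ell$ is even, for all $j\le r$
\[
\|\pi(s_j)\|_\ell^\ell\le2\sum_gs_j^\ell(g)\frac{\chi_\nu(g)}{\chi_\nu(1)}
\le2\big(s_r^\ell(A)+r^\ell e^{-c_1k}\big)\le(2B)^\ell .
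\]
Apply Theorem \ref{thm:compression} with $2B$ in place of $B$ and with $u=6$. The
implication then fails for a given $\pi$ with probability at most $e^{-6\sqrt k}$.
By \eqref{eq:count}, the total failure probability is at most
$\sum_{k_0<k\le n}e^{-\sqrt k}\le n^{-5}$.
\end{proof}

For short words, $s_r^\ell(A)$ can be bounded by the standard exposure argument,
see \cite{BS87,EJ22}.

\begin{lem}\label{lem:exposure}
For even $2\le\ell\le8n^{1/4}$ we have $\E[s_r^\ell(A)]\le(2\sqrt r)^\ell$.
\end{lem}

\begin{proof}
Let $w$ be a nontrivial reduced word of length at most $\ell$, evaluated at
$g_1,\ldots,g_r$. Let $t=10\ell$, and choose independent uniform points
$x_1,\ldots,x_t\in[n]$. Follow their trajectories under $w$ one after the other,
exposing the values of the permutations only when they are needed. At most
$t(\ell+1)\le n/2$ points are ever visited.

Since $w$ is reduced, a step from a point that is being visited for the first time
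uses an unexposed value. This value is uniform among at least $n/2$ points. The same
is true in $\mathfrak A_n$, which is $(n-2)$-transitive. If $w$ fixes $x_i$, then
either $x_i$ had been visited before, or one of these steps lands on a visited
point. Given the past, this has probability at most $2t(\ell+1)^2/n$. Therefore
$\E(\fix(w)/n)^t\le(2t(\ell+1)^2/n)^t$, and for large $n$
\[
\P(w\in A)\le\big(4t(\ell+1)^2/n\big)^t\le n^{-t/5}\le r^{-\ell}.
\]
Each of the $(2r)^\ell$ words of length $\ell$ has weight $2^{-\ell}$ in $s_r^\ell$,
and at most $2^\ell(2r)^{\ell/2}$ of them are trivial in the free group. Hence
$\E[s_r^\ell(A)]\le(2r)^{\ell/2}+1\le(2\sqrt r)^\ell$.
\end{proof}

The sign representation of $\mathfrak S_n$ contributes at most $\sqrt r$ to
$\E[r\lambda(\Gamma,r)]$, and we set it aside. The other nontrivial irreducible
representations have dimension at least $n-1$. We treat them in three ranges.

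\begin{itemize}
\item \textbf{Levels $k\le k_0$.} Apply Theorem \ref{thm:main} with
$t=5\sqrt{k_0}+3\log n\le Cm$. Since $r\ge m$,
\[
r^{1/3}m^{2/3}=\sqrt{rm}\,(m/r)^{1/6}\le C\Phi .
\]
By \eqref{eq:count}, with probability at least $1-n^{-3}$ all these representations
satisfy $\|\pi(s_r)\|\le C\Phi$.

\item \textbf{Levels $k_0<k\le9\sqrt n$.} Here $12\log n\le\ell_k\le8n^{1/4}$. By
Lemma \ref{lem:exposure} and Markov's inequality, with probability at least
$1-2n^{-12}$ we have $s_r^\ell(A)\le(2e\sqrt r)^\ell$ for all even $\ell$ in this
interval. Lemma \ref{lem:criterion} then gives $\|\pi(s_r)\|\le C\Phi$.

\item \textbf{Levels $k>9\sqrt n$.} Work on the event that
$\|\pi(s_r)\|\le B_1:=C\Phi$ in the first two ranges. Let $\ell=\ell_k\le3\sqrt n$,
and let $\Omega$ be the set of $3\ell$-tuples of distinct points of $[n]$. The group
$\Gamma$ is transitive on $\Omega$, and $|\Omega|\ge(n/2)^{3\ell}\ge r^\ell$. By
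Young's rule, the constituents of $\mathbb C^\Omega$ come from partitions with
$\nu_1\ge n-3\ell$, so the nontrivial ones belong to the first two ranges. Every
element of $A$ fixes at least a fraction $4^{-3\ell}$ of $\Omega$. Computing the
normalized trace of $s_r^\ell$ on $\mathbb C^\Omega$, we find
\[
4^{-3\ell}s_r^\ell(A)\le B_1^\ell+\frac{r^\ell}{|\Omega|}\le2B_1^\ell .
\]
Lemma \ref{lem:criterion} with $B=128B_1$ gives $\|\pi(s_r)\|\le C\Phi$.
\end{itemize}

The exceptional events have total probability at most $n^{-2}\le1/r$, and
$\|\pi(s_r)\|\le r$ always holds. Hence $\E[r\lambda(\Gamma,r)]\le C\Phi$.\qed

\subsection{Proof of Theorem \ref{thm:simple}}

The claim is trivial for groups of bounded order. By the classification of finite
simple groups and Theorem \ref{thm:sym}, we may therefore assume that $\Gamma$ is a
large simple group of Lie type. Let $d$ be its rank.

If $\Gamma$ is classical over $\mathbb F_q$, let $\mathbb F_Q^n$ be its natural
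module, where $Q=q^2$ for unitary groups and $Q=q$ otherwise. The \emph{support}
$\supp(g)$ is the codimension of the largest eigenspace of a lift of $g$, over the
algebraic closure. We use three known facts, in which $\chi$ is any nontrivial
irreducible character of $\Gamma$.
\begin{enumerate}
\item[(F1)] $\chi(1)\ge|\Gamma|^{c/d}$ (Landazuri and Seitz \cite{LS74}).
\item[(F2)] $|\chi(g)|\le\chi(1)^{1-c\log|g^\Gamma|/\log|\Gamma|}$, where $g^\Gamma$
is the conjugacy class of $g$. For classical groups, equivalently,
$|\chi(g)|\le\chi(1)^{1-c\supp(g)/n}$ (Larsen and Tiep \cite{LT24}).
\item[(F3)] $\cl(\Gamma)\le28q^n$ for classical groups (Fulman and Guralnick
\cite{FG12}).
\end{enumerate}

\begin{lem}\label{lem:lie}
There is $c_0\in(0,1)$ such that every large simple group $\Gamma$ of Lie type acts
transitively on a set $\Omega$ with the following properties.
\begin{enumerate}
\item $\mathbb C^\Omega$ has at most $1/c_0$ irreducible constituents.
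\item $\cl(\Gamma)\le|\Omega|^{1/c_0}$ and $\log|\Gamma|\le\log^3|\Omega|$.
\item Let $\varphi(g)$ be the fraction of $\Omega$ fixed by $g$. For every $g$ and
every nontrivial irreducible $\chi$,
\[
|\chi(g)|/\chi(1)\le\big(\varphi(g)+|\Omega|^{-1}\big)^{c_0}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Property (3) is trivial for $g=1$, so let $g\ne1$.

Suppose first that $\Gamma$ is classical with $n\ge100$. Let $\Omega$ be the set of
singular lines of the natural module, which means all lines in the linear and
symplectic cases. The action is transitive and has at most three orbits on
$\Omega^2$, which gives (1).

By Warning's theorem \cite{War35}, a quadratic form in $N$ variables over
$\mathbb F_q$ has at least $q^{N-2}$ zeros. A Hermitian form, evaluated on the
diagonal, is a quadratic form over $\mathbb F_q$ in twice as many variables. Hence
a subspace of dimension $N\ge3$ contains at least $(Q^{N-2}-1)/(Q-1)\ge Q^{N-3}$
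elements of $\Omega$. In particular $Q^{n-3}\le|\Omega|\le Q^n$. Property (2) now
follows from (F3) and $|\Gamma|\le Q^{n^2}$.

Let $s=\supp(g)\ge1$. If $s<n/2$, then the largest eigenspace is unique, so its
eigenvalue lies in $\mathbb F_Q$. In this case $\varphi(g)\ge Q^{-s-3}\ge Q^{-4s}$.
If $s\ge n/2$, then $|\Omega|^{-1}\ge Q^{-4s}$. On the other hand, (F1) and (F2)
give $|\chi(g)|/\chi(1)\le Q^{-cs}$. This proves (3).

In all remaining cases the rank is bounded. Let $\Omega$ be the set of cosets of a
Borel subgroup. By the Bruhat decomposition, the number of orbits on $\Omega^2$ is
the order of the Weyl group, which gives (1). By (F1), every proper subgroup has
index at least $|\Gamma|^c$. Applying this to the Borel subgroup gives (2). Applying
it to the centralizer of $g$, and then using (F2) and (F1), gives
$|\chi(g)|/\chi(1)\le|\Gamma|^{-c}\le|\Omega|^{-c}$. This proves (3).
\end{proof}

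We return to the theorem. Put $m=m(|\Gamma|)$. We may assume that
$m\le r\le\log|\Gamma|$. By Theorem \ref{thm:main} with $t=m+\log(1/c_0)$ and
property (1), with probability at least $1-e^{-m}\ge1-1/r$, every nontrivial
constituent $\pi$ of $\mathbb C^\Omega$ satisfies
\begin{equation}\label{eq:points}
\|\pi(s_r)\|\le\varepsilon r,\qquad\varepsilon:=C\sqrt{m/r}\ge1/r .
\end{equation}
Let $\ell$ be the largest even integer with $r^\ell\le|\Omega|$. Since
$\log r\le m$ and $\Gamma$ is large, property (2) gives
\[
\ell\ge\frac{\log|\Omega|}{2\log r}\ge2\log(r+1).
\]
Consider the probability measure $\mu=(s_r/r)^\ell$. On the event
\eqref{eq:points}, its normalized trace on $\mathbb C^\Omega$ satisfies
$\sum_g\mu(g)\varphi(g)\le\varepsilon^\ell+|\Omega|^{-1}$. Now let $\pi$ be any
nontrivial irreducible representation, with character $\chi$. By property (3) and
Jensen's inequality, for all $j\le r$,
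\[
\|\pi(s_j)\|_\ell^\ell\le r^\ell\sum_g\mu(g)\frac{|\chi(g)|}{\chi(1)}
\le r^\ell\big(\varepsilon^\ell+2|\Omega|^{-1}\big)^{c_0}
\le\big(2r\varepsilon^{c_0}\big)^\ell .
\]
Apply Theorem \ref{thm:compression} to each $\pi$, with $B=2r\varepsilon^{c_0}$ and
$u=4(1+1/c_0)\log r\le C\sqrt r$. The total failure probability is at most
\[
\cl(\Gamma)\,e^{-u\ell/2}\le|\Omega|^{1/c_0}|\Omega|^{-1-1/c_0}\le1/r .
\]
Therefore
\[
\E[\lambda(\Gamma,r)]\le C\Big(\varepsilon^{c_0}+\sqrt{\frac mr}\Big)+\frac2r
\le C\Big(\frac mr\Big)^{c_0/2},
\]
which proves Theorem \ref{thm:simple}.\qed

\subsection{Proof of Corollary \ref{cor:gap}}

The element $s_{r+1}/(r+1)$ is the average of $r+1$ elements, each distributed as
$s_r/r$. Hence $\E[\lambda(\Gamma,r)]$ is nonincreasing in $r$. If $|\Gamma|$ is
large in terms of $\varepsilon$, Theorems \ref{thm:sym} and \ref{thm:simple}
therefore give $\E[\lambda(\Gamma,r)]\le\varepsilon/2$ for all
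$r\ge C_\varepsilon\log\log|\Gamma|$. For the finitely many remaining groups, the
same follows from \eqref{eq:AR} after increasing $C_\varepsilon$. Changing one
generator changes $\lambda(\Gamma,r)$ by at most $2/r$, so the bounded differences
inequality completes the proof.\qed

\section{Discussion and open questions}

\begin{itemize}
\item Does a bounded number of random elements suffice in Corollary \ref{cor:gap}?
By Theorem \ref{thm:main}(2), irreducibility alone cannot give this. However, the
proof of Theorem \ref{thm:compression} needs only a bounded number of rounds when
$\ell\ge c\log D$. For $\mathfrak S_n$, what is missing is a bound on the number of
fixed points of random words of length $cn\log n$.

\item Can the exponent $c$ in Theorem \ref{thm:simple} be taken to be $1/2$, as it
is for alternating groups? The loss comes from Lemma \ref{lem:lie}(3).

\item For $r\ge(\log D)^\delta$, Theorem \ref{thm:main} gives a norm of order
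$\sqrt r$. Does the free value $(2+o(1))\sqrt r$, known from \cite{BH24} for
$r\gg\log^4D$, persist in this larger range for simple groups?
\end{itemize}

\end{document}
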